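# Link Floer homology obstructs Lagrangian and symplectic cobordisms of every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Legendrian invariants in knot Floer homology are known to obstruct Lagrangian concordances and decomposable Lagrangian cobordisms. We remove both restrictions. Every symplectic cobordism of transverse links in a Liouville cobordism gives an $\mathbb F[U]$-linear map on collapsed link Floer homology that preserves the transverse invariant. The same holds for every oriented Lagrangian cobordism without caps, exact or not.

## 1. Introduction

Let $\mathbb F=\mathbb Z/2$. Contact 3-manifolds are cooriented, and are closed and connected unless stated otherwise.

Let $(W,\lambda)$ be a Liouville cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, with Liouville field $Z$. A *cobordism* from a link $K_-\subset Y_-$ to a link $K_+\subset Y_+$ is a compact, oriented, properly embedded surface with boundary $K_+-K_-$ that is tangent to $Z$ near $\partial W$. Closed components are discarded. The cobordism is *symplectic* if $d\lambda$ is positive on it, and *Lagrangian* if $d\lambda$ vanishes on it. Its ends are then transverse or Legendrian, respectively. A *cap* is a component disjoint from $Y_+$. By Stokes' theorem, symplectic cobordisms have no caps.

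Call a link *admissible* if it is a null-homologous knot, or a nonempty link with null-homologous components in a rational homology sphere. An admissible Legendrian link has an invariant
$$\mathfrak L(\Lambda)\in H(\Lambda):=cHFL^-(-Y,\Lambda,\mathfrak t_\xi),$$
defined by Lisca–Ozsváth–Stipsicz–Szabó for knots [LOSS] and by Cavallo for links [Cav]. For knots, $cHFL^-=HFK^-$. Legendrian approximation gives the transverse invariant $\mathfrak T(T)\in H(T)$. Setting $U=0$ in the chain complex gives $\widehat{\mathfrak L}$ and $\widehat{\mathfrak T}$.

In the standard $S^3$, the classes $\widehat{\mathfrak L}(\pm\Lambda)$ are the computable GRID invariants $\widehat\lambda^\pm(\Lambda)$. This is proved for knots in [BVV], and [Cav, §1] notes that the argument extends to links. Our proofs do not use this identification.

### Previous results

Do these invariants obstruct Lagrangian cobordisms in general? The best results I know are the following.

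| Source | Cobordisms obstructed | Version |
|---|---|---|
| Baldwin–Sivek [BS2, BS3] | concordances in symplectizations | hat |
| Golla–Juhász [GJ] | regular concordances in Weinstein cobordisms | hat |
| Baldwin–Lidman–Wong [BLW] | decomposable, any genus, in $\mathbb R\times\mathbb R^3$ | hat |
| Jubeir et al. [J+] | decomposable, any genus, in $\mathbb R\times\mathbb R^3$ | filtered |
| Tovstopyat-Nelip [TN] | decomposable, any genus, in Weinstein cobordisms | minus |

General cobordisms of positive genus were left open; see [BLW, Table 1]. Non-decomposable cobordisms between knots exist in every positive genus [GK], so this case does not reduce to the decomposable one. Blackwell et al. [B+] proposed looking for cobordisms of positive genus that violate the obstruction of [BLW].

### New results

**Theorem 1.** *Suppose there is a symplectic cobordism from $T_-$ to $T_+$ in a Liouville cobordism, where $T_\pm$ are admissible transverse links. Then there is a homogeneous $\mathbb F[U]$-linear map*
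$$H(T_+)\to H(T_-),\qquad \mathfrak T(T_+)\mapsto\mathfrak T(T_-).$$

**Theorem 2.** *Suppose there is a Lagrangian cobordism without caps from $\Lambda_-$ to $\Lambda_+$ in a Liouville cobordism, where $\Lambda_\pm$ are admissible Legendrian links. Then there is a homogeneous $\mathbb F[U]$-linear map $H(\Lambda_+)\to H(\Lambda_-)$ sending $\mathfrak L(\Lambda_+)$ to $\mathfrak L(\Lambda_-)$.*

The Lagrangian need not be decomposable, regular or exact, and $W$ need not be Weinstein.

**Corollary 3.** *If an admissible transverse link $T$ bounds a symplectic surface in a Liouville filling, then $\mathfrak T(T)$ generates a free direct summand of $H(T)$.*

**Corollary 4.** *Let $\Lambda_\pm\subset(\mathbb R^3,\xi_{\rm std})$ be Legendrian links. Suppose that, for one choice of $\epsilon=\pm1$,*
$$\widehat{\mathfrak L}(\epsilon\Lambda_+)=0\quad\text{and}\quad\widehat{\mathfrak L}(\epsilon\Lambda_-)\ne0 .$$
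*Then the symplectization contains no Lagrangian cobordism without caps from $\Lambda_-$ to $\Lambda_+$. If $\Lambda_\pm$ are knots, it contains no Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$ at all.*

For every $g\ge0$, [BLW, Theorem 1.6] gives knots that satisfy this hypothesis, are smoothly cobordant with genus $g$, and have the classical invariants required for a Lagrangian cobordism of that genus. Corollary 4 shows that no such cobordism exists. It also shows that the strategy proposed in [B+] cannot succeed for knots.

The maps we construct are not claimed to be canonical. We do not treat Lagrangian cobordisms with caps between links of several components.

### Method

Cavallo's key idea is to compute a link invariant from an open book adapted to the link, using one variable $U$ for all components. We show that this collapsed invariant is unchanged when pairs of pants are glued to the page along the link (§3). We then move all the topology of a symplectic cobordism into the page, leaving only a cylinder (§4). For cylinders, the method of Baldwin and Sivek controls vanishing of the invariant. Connected sums with non-loose knots, the other main tool of [Cav], turn this into a module map (§5).

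For elements $m,n$ of two $\mathbb F[U]$-modules, write $m\succeq n$ if some $\mathbb F[U]$-linear map sends $m$ to $n$. Write $m\sim n$ if $m\succeq n\succeq m$. Passing to a direct summand containing $m$ does not change its $\sim$-class.

## 2. Quoted results

All knots in this section are null-homologous.

**(A) Sums and stabilizations** [LOSS, §7]. There is a quasi-isomorphism from the tensor product over $\mathbb F[U]$ of the complexes of $T$ and $J$ to the complex of $T\#J$. It sends $\mathfrak T(T)\otimes\mathfrak T(J)$ to $\mathfrak T(T\#J)$. By the Künneth theorem,
$$H(T)\otimes_{\mathbb F[U]}H(J)\to H(T\#J)$$
is injective, and is an isomorphism when $H(J)$ is free. Transverse stabilization multiplies $\mathfrak T$ by $U$.

**(B) Bindings** [VV, OSt]. If $B$ is the connected binding of a supporting open book of genus $g$, then $\widehat{\mathfrak T}(B)\neq0$. Its Alexander grading is $(sl(B)+1)/2=g$.

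**(C) Sutured limits** [EVZ]. The class $\mathfrak L(\Lambda)$ of a knot is the direct limit of the sutured contact classes $EH(S_-^i\Lambda)$ of the complements of its negative stabilizations. In particular, $\mathfrak L(\Lambda)=0$ if and only if $EH(S_-^i\Lambda)=0$ for some $i\geq 0$.

**(D) Contact closures** [BS1; BS3, Theorem 1.3]. A contact manifold $M$ with convex boundary has contact closures $M\cup Q$, with a distinguished curve $\eta\subset Q$. The construction of $(Q,\eta)$ uses only the contact structure near $\partial M$. For closures of sufficiently large genus, $EH(M)=0$ if and only if the monopole contact class of $M\cup Q$, with Novikov coefficients twisted by $\eta$, vanishes.

**(E) Liouville naturality** [HT, Theorem 1.9], in the form used in [BS2, §4]. Suppose a Liouville cobordism contains a relative 2-cycle with boundary $\eta_+-\eta_-$. The induced monopole Floer map sends the $\eta_+$-twisted contact class of the positive end to the $\eta_-$-twisted contact class of the negative end, up to a unit.

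**(F) Immersed curves** [HRW, HW]. Draw one period of the immersed curve of $K\subset S^3$, with pegs at half-integer heights on a vertical line $\ell$, and pull it tight. Its intersections with $\ell$ form a basis of $\widehat{HFK}(K)$, with Alexander grading given by height. An arc to the right of $\ell$ joining heights $s$ and $s-k$ gives a summand $\mathbb F[U]/U^k$ of $HFK^-(K)$, generated in grading $s$.

In this convention, the curve of the right-handed trefoil arrives from the left and passes over the peg at $\frac12$. It returns to the left between the pegs at $\pm\frac12$, passes under the peg at $-\frac12$, and leaves to the right.

To obtain the curve of the $(p,q)$-cable, place $p$ copies side by side, each stretched vertically by $p$ and each $q$ units lower than the preceding one. Join their ends and slide all pegs horizontally onto one line.

## 3. Gluing pairs of pants to the page

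### 3.1 The adapted diagram

Every transverse link $T=T_1\cup\dots\cup T_n$ is part of the binding of a supporting open book $(S,\varphi)$ [BEV, §3]. After a positive stabilization along a boundary-parallel arc, we may assume $T\ne\partial S$.

Call disjoint properly embedded arcs $a_1,\dots,a_m\subset S$ *adapted to $T$* if:

1. for $i\le n$, the arc $a_i$ joins $T_i$ to $\partial S\setminus T$, and the remaining arcs miss $T$;
2. the arcs cut $S$ into $n$ discs, each containing one of the intervals $T_i\setminus a_i$.

To construct such arcs, first choose $a_1,\dots,a_n$. For $2\le i\le n$, add the frontier of a neighbourhood of $T_i\cup a_i$. Then cut what remains into a disc.

Obtain $b_i$ from $a_i$ by pushing its endpoints slightly in the direction of $\partial S$, so that the two arcs cross once, at $x_i$. On the surface $S\cup-S$, let $\alpha_i$ be the double of $a_i$, and let $\beta_i=b_i\cup\varphi(b_i)$. Place a point $z_i$ in each of the $n$ large regions of $S$. Place $w_i$ on $T_i$, in the thin strip between $a_i$ and $b_i$.

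Form the Floer complex of $(S\cup -S,\boldsymbol\beta,\boldsymbol\alpha)$ over $\mathbb F[U]$, counting discs that miss every $z_i$ with weight
$$U^{\,n_{w_1}+\dots+n_{w_n}}.$$
The generator $\mathbf x=\{x_i\}$ is a cycle.

The curves in $S$ parallel to the $T_i$, with the boundary orientation, form a Legendrian approximation of $T$; see [VV, §3.1]. The diagram just constructed is Cavallo's adapted diagram for this link, and for $n=1$ it is the diagram of [LOSS]. (Placing $w_i$ at the other end of its strip would reverse that component.) Thus $[\mathbf x]=\mathfrak T(T)$ when $T$ is admissible.

### 3.2 Small triangles

We use a version of the local argument of [HKM]. Suppose $\boldsymbol\gamma$ replaces $\boldsymbol\alpha$ or $\boldsymbol\beta$ after an isotopy or handleslide that avoids the basepoints. The associated triangle map is a quasi-isomorphism [OS1, OS2].

Assume that near each $x_i$ the curves look as they do when $\gamma_i$ is a small translate of the curve it replaces. Then $\alpha_i,\beta_i,\gamma_i$ bound a small triangle $\Delta_i$ containing no basepoints. Its vertices are $x_i$, the coordinate $\Theta_i$ of the top generator, and a new point $x_i'$.

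Call the index $i$ *shielded* if both of the following regions contain a $z$-basepoint: the region opposite $\Delta_i$ at $x_i$, and the region across the $\gamma_i$-side of $\Delta_i$.

**Lemma 5.** *Suppose the indices can be ordered so that each is shielded once the curves with earlier indices are erased. Then the triple diagram is weakly admissible, and the triangle map sends $\mathbf x$ to $\mathbf x'$.*

*Proof.* Take a nonnegative triangle domain with inputs $\mathbf x$ and $\Theta$ that misses the $z$-basepoints, and let $i$ be shielded. Denote its multiplicities by $t$ in $\Delta_i$, by $e,e'$ across the sides $x_i\Theta_i$ and $x_ix_i'$, and by $v,v'$ opposite $\Delta_i$ at $\Theta_i$ and $x_i'$. The corner equations are
$$t-e-e'=1,\qquad t+v-e=1,\qquad t+v'-e'=\varepsilon,$$
where $\varepsilon=1$ if the output contains $x_i'$, and $\varepsilon=0$ otherwise.

These give $v+e'=0$ and $1+e+v'=\varepsilon$. Hence $t=\varepsilon=1$ and the other four multiplicities vanish. After subtracting $\Delta_i$, the boundary of the domain contains no part of $\alpha_i$, $\beta_i$ or $\gamma_i$, so these curves can be erased.

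By induction the domain is $\sum\Delta_i$, which has a unique holomorphic representative. The same argument with all right-hand sides zero shows that every nonnegative periodic domain missing the $z$-basepoints is zero. ∎

### 3.3 Knotification

Let $P_n$ be a planar surface with $n+1$ boundary circles. Glue $n$ of them to $T$. Let $\kappa T$ be the remaining circle, regarded as a binding component of $(S\cup P_n,\varphi\cup\mathrm{id})$. It is a transverse knot in $Y\#(n-1)(S^1\times S^2)$, and is null-homologous when $T$ is.

Topologically, $\kappa T$ is the knotification of [OS1], whose Floer complex is studied in [BLZ]. We need to follow the transverse class.

**Proposition 6.** *If $T$ is admissible, then $\mathfrak T(T)\sim\mathfrak T(\kappa T)$.*

*Proof.* Attach a 1-handle $h$ to $S$ joining $T_1$ to $T_2$, away from the thin strips, and extend $\varphi$ by the identity. Call the new page $S'$ and the merged boundary circle $T_{12}$. We will transform the diagram into one adapted to $T_{12}\cup T_3\cup\dots\cup T_n$, preserving $[\mathbf x]$ up to $\sim$. This is a statement about diagrams only, so it can be applied $n-1$ times, which proves the proposition.

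First use the old arcs on $S'$. This adds a tube joining the regions of $z_1$ and $z_2$. Counted discs avoid these regions, so the complex is unchanged. Replace $z_1,z_2$ by a single point $z$ in the large region of $S'$, away from the arcs and the boundary.

Add a point $w$ next to $w_1$, so that along $T_{12}$ we meet, in order,
$$\alpha_1,\ w_1,\ w,\ \beta_1,\ \alpha_2,\ w_2,\ \beta_2 .$$
For now $w$ carries no weight.

*Step 1: a finger move.* Push $\alpha_2$ backwards along $T_{12}$, across $\beta_1$ and $w$. The order becomes
$$\alpha_1,\ w_1,\ \alpha_2,\ w,\ \beta_1,\ w_2,\ \beta_2. \tag{1}$$
This isotopy avoids all basepoints in use, and every index is shielded. By Lemma 5 it preserves $[\mathbf x]$.

*Step 2: changing the weights.* The finger creates two points $y,y'\in\alpha_2\cap\beta_1$. They are the vertices of a bigon containing $w$. Call a generator *old* if it contains neither of them.

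The double of the cocore of $h$ misses the $\beta$-curves. It meets the $\alpha$-curves only in two points of the finger, which separate $y,y'$ from the other intersection points on $\alpha_2$. A domain joining an old generator to one containing $y$ or $y'$ would have boundary crossing this circle an odd number of times, which is impossible. So the old generators span a direct summand, and it contains $\mathbf x$.

At the vertex of the bigon lying in $S'$, the four quadrants belong, in cyclic order, to the regions of $z,w_1,w,w_2$. A domain between old generators has no corner there. If $n_z=0$, it follows that
$$n_w=n_{w_1}+n_{w_2}.$$
We may therefore discard $w_1,w_2$ and give $w$ the weight $U$, without changing this summand.

*Step 3: an arc slide.* Let $a_2'$ be obtained by sliding $a_2$ over $a_1$ along the segment of $T_{12}$ used above. Choose it disjoint from the finger and from the first thin strip, and so close to $a_2$ that it crosses $b_2$ once, near $x_2$. Let $b_2'$ be its standard push-off.

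Replace $\alpha_2$ by the double of $a_2'$, and then replace $\beta_2$ by $b_2'\cup\varphi(b_2')$. These are handleslides over $\alpha_1$ and $\beta_1$. Their pairs of pants meet $T_{12}$ in the segments $[\alpha_1,\alpha_2]$ and $[\beta_1,\beta_2]$ of (1). Neither contains $w$ or any other remaining basepoint.

For each slide, perturb the new curves to form the small triangles. Index 2 is shielded, because both sides of the three nearly parallel curves at $\Delta_2$ border the large region of $S'$. Once these three curves are erased, every other index is shielded. By Lemma 5, both slides preserve $[\mathbf x]$.

Both endpoints of $a_2'$ lie on $\partial S\setminus T$, so only $a_1$ meets $T_{12}$. Both sides of $a_2$ lay on the disc containing $h$, so the slide replaces that disc by another disc and leaves the others unchanged. The new arcs are therefore adapted, and $w$ is in the prescribed position. ∎

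Let $F_g$ be a surface of genus $g$ with one boundary circle, and let $B_g$ be the binding of $(F_g,\mathrm{id})$.

**Lemma 7.** *For every null-homologous transverse knot $K$, we have $\mathfrak T(K\#B_g)\sim\mathfrak T(K)$.*

*Proof.* The group $\widehat{HFK}(B_g)$ has dimension $2^{2g}$ [OS1, §9]. This equals the dimension of $\widehat{HF}(\#^{2g}S^1\times S^2)$, so $H(B_g)$ is free. By (B), the homogeneous element $\mathfrak T(B_g)$ is not divisible by $U$, so it belongs to a basis. Now apply (A). ∎

## 4. Moving a cobordism into the page

Say that $T_0\subset Y_0$ *flows to* $T_1\subset Y_1$ if there is a Liouville cobordism from $Y_0$ to $Y_1$ in which every Liouville trajectory starting on $T_0$ reaches $Y_1$, and the endpoints form $T_1$.

**Proposition 8.** *Let $\Sigma\subset W$ be a symplectic cobordism from $T_-$ to $T_+$, with $T_-$ part of the binding of a supporting open book $(S,\varphi)$. Let $T'$ be the positive boundary of $\Sigma$, regarded as part of the binding of*
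$$(S\cup_{T_-}\Sigma,\ \varphi\cup\mathrm{id}).$$
*Then $T'$ flows to $T_+$.*

*Proof.* Complete $W$ and $\Sigma$ by cylindrical ends.

*Step 1: a normal form.* Choose a contact form $\alpha$ adapted to $(S,\varphi)$ that equals
$$(1-r^2)\,d\zeta+r^2\,d\theta$$
near each component of $T_-$. Here $\zeta$ is the coordinate along that component and $\theta$ is the open book projection.

On the symplectization of this neighbourhood, put $p=e^s(1-r^2)$ and $u=e^sr^2$. Then
$$\lambda=p\,d\zeta+u\,d\theta,\qquad Z=p\,\partial_p+u\,\partial_u. \tag{2}$$
The graph of $c\alpha$ is $\{p+u=c\}$, and $\Sigma$ is $\{u=0\}$.

Every component of $\Sigma$ meets $Y_+$. Hence the framing given by $\theta$ extends over the normal bundle of $\Sigma$. Choose standard coordinates near $T_+$ that induce the resulting framing. Then (2) also holds at the positive end.

The relative symplectic neighbourhood theorem extends these coordinates along $\Sigma$. It identifies a neighbourhood of $\Sigma$ with a neighbourhood of $\Sigma\times0$ in $\Sigma\times\mathbb C$, with
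$$d\lambda=d\mu+du\wedge d\theta,\qquad \mu=\lambda|_\Sigma .$$
Here $(\sqrt{2u},\theta)$ are polar coordinates on $\mathbb C$.

The form $\lambda-\mu-u\,d\theta$ is closed, pulls back to zero on $\Sigma$, and vanishes over the ends. Integrating along the fibres writes it as $df$, with $f=0$ over the ends. Subtract $d(\chi f)$ from $\lambda$, where $\chi$ is a cutoff equal to $1$ near $\Sigma$. This compactly supported change arranges that, near $\Sigma$,
$$\lambda=\mu+u\,d\theta,\qquad Z=Z_\mu+u\,\partial_u , \tag{3}$$
where $Z_\mu$ is the Liouville field of $\mu$.

*Step 2: a hypersurface.* Choose $c$ so small, and $C$ so large, that the graph of $c\alpha$ and the positive cylinder $\{p\ge C-1,\ u=0\}$ lie in the unchanged ends. Let $\Sigma_0$ be the part of $\Sigma$ between $p=c$ at the negative end and $p=C-1$ at the positive end. For small $\delta>0$, form a smooth closed hypersurface $Y'$ from four pieces:

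1. The graph of $c\alpha$, with the solid tori $\{u<2\delta\}$ around $T_-$ removed.
2. At the negative end, the preimage of a curve in the $(p,u)$-plane from $(c-2\delta,2\delta)$ to $(c,\delta)$. It starts along $p+u=c$ and ends along $u=\delta$.
3. The product $\Sigma_0\times\{u=\delta\}$.
4. At the positive end, the preimage of a curve from $(C-1,\delta)$ to $(C,0)$. It starts along $u=\delta$ and ends along $p+u=C$.

Choose both curves with $\dot p>0$ and $\dot u\le0$. Then $p\dot u-u\dot p<0$ along them. By (2) and (3), $Y'$ is transverse to $Z$, so $\lambda|_{Y'}$ is a contact form.

The function $\theta$ extends the open book projection over the three new pieces. The new page is $S\cup\Sigma$, and the new binding is $T'=\{p=C,\ u=0\}$. The vector field $\partial_\theta$ has identity return map on the new pieces and is meridional at $T'$. So the monodromy is $\varphi\cup\mathrm{id}$.

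On the new parts of a page, $d\lambda$ restricts to $dp\wedge d\zeta$ or $d\mu$, both of which are positive. On $T'$ we have $\lambda=C\,d\zeta>0$. Hence this open book supports $\ker\lambda|_{Y'}$.

The region between $Y'$ and a high level of the positive end is a Liouville cobordism from $Y'$ to $Y_+$. By (2), its Liouville flow carries $T'$ to $T_+$. ∎

The same model gives a cobordism to the knotification. The construction resembles Avdek's symplectic handles [Av]. We use the following standard fact.

(∗) *Let a 1-form with positive differential be given near the boundary of a compact oriented surface. If its integral over the boundary of each component is positive, then its germ along the boundary extends to a primitive of an area form.*

To prove this, extend the form arbitrarily to $\mu_0$. Choose an area form that agrees with $d\mu_0$ near the boundary and has the same integral on each component. The difference has a primitive supported in the interior, which we add to $\mu_0$.

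**Lemma 9.** *There is a symplectic cobordism, diffeomorphic to $P_n$, from $T$ to $\kappa T$ in a Liouville cobordism.*

*Proof.* Choose $\alpha$ and coordinates (2) near $T$ as above. By (∗), $P_n$ has a primitive $\mu$ of an area form that equals $p\,d\zeta$ on collars of the boundary. We can take $\frac12<p<2$ on the negative collars and $C-2<p<C+1$ on the positive collar, with $C$ large.

Take the part of the symplectization strictly below the graph of $2\alpha$. Glue to it
$$\big(\operatorname{int}P_n\times\{u<3\delta\},\ \mu+u\,d\theta\big)$$
by identifying points with equal coordinates over the negative collars. Step 2 above, with $c=1$, constructs $Y'$ in this manifold. The region between the graph of $\alpha/4$ and $Y'$ is the required Liouville cobordism, and $\{u=0\}$ is the required surface. ∎

## 5. Knots related by the Liouville flow

**Lemma 10.** *Let $T_0,T_1,J$ be null-homologous transverse knots, and suppose $T_0$ flows to $T_1$. If $\mathfrak T(T_1\#J)=0$, then $\mathfrak T(T_0\#J)=0$.*

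*Proof.* We use the replacement construction of [BS2, §4]. Suppose every trajectory from a compact 3-dimensional submanifold $N\subset Y_0$ reaches $Y_1$. The union of these trajectories has the form
$$\{(s,x):x\in N,\ 0\le s\le\tau(x)\},\qquad \lambda=e^s\alpha_0 ,$$
where $\tau>0$ is smooth. Let $Q$ be a compact contact manifold that agrees with $N$ near the boundary. Extend $\alpha_0$ and $\tau$ over $Q$, and replace the displayed set by the corresponding set over $Q$. The result is a Liouville cobordism in which $N$ has been replaced by $Q$ at both ends.

The flow carries a neighbourhood of $T_0$ contactomorphically onto a neighbourhood of $T_1$. Performing the connected sum with $J$ in this neighbourhood is a replacement of the kind just described. So $K_0=T_0\#J$ flows to $K_1=T_1\#J$.

Choose a Legendrian approximation $\Lambda_0$ close to $K_0$. It flows to an approximation $\Lambda_1$ of $K_1$. By (C), after negatively stabilizing both, we may assume $EH(\Lambda_1)=0$.

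The flow identifies standard neighbourhoods of $\Lambda_0$ and $\Lambda_1$. Hence a single piece $(Q,\eta)$, of sufficiently large genus, gives contact closures of both complements as in (D). Replacement gives a Liouville cobordism between the closures. The trajectories through $\eta$ form an annulus joining the two copies of $\eta$.

By (D), the twisted contact class of the upper closure vanishes. By (E), so does that of the lower closure. By (D) again, $EH(\Lambda_0)=0$, and (C) gives $\mathfrak T(K_0)=0$. ∎

We now choose knots $J$ that test divisibility by powers of $U$.

**Lemma 11.** *For every $k\ge1$ there is a transverse knot $J_k$ in some contact structure on $S^3$ such that $\mathfrak T(J_k)$ generates a direct summand $\mathbb F[U]/U^k$ of $H(J_k)$.*

*Proof.* Let $J_k$ be the $(k,1)$-cable of the left-handed trefoil. It is fibred, and we regard it as the binding of its open book. Then $H(J_k)$ is $HFK^-$ of the $(k,-1)$-cable of the right-handed trefoil. Its top Alexander grading is one-dimensional and, by (B), is spanned by $\mathfrak T(J_k)$.

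Apply (F) with $(p,q)=(k,-1)$. The rightmost copy of the trefoil curve is the highest. Let $h$ be the height of the upper of the two pegs around which it turns. The highest intersection with $\ell$ occurs where the curve passes over this peg.

The curve then descends to the right of this peg and to the left of the next peg of the same copy, at height $h-k$. The pegs at heights $h-1,\dots,h-k+1$ belong to copies farther to the left, so the curve passes to their right. Thus the highest intersection is the upper end of a right arc of length $k$. The corresponding summand is generated by $\mathfrak T(J_k)$. ∎

The next lemma is a graded form of the classical comparison of height sequences for abelian groups.

**Lemma 12.** *Let $m\in M$ and $n\in N$ be homogeneous elements of finitely generated graded $\mathbb F[U]$-modules, where $\deg U=-1$. Suppose that, for all $j\ge0$ and $k\ge1$,*
$$U^jm\in U^kM\ \Longrightarrow\ U^jn\in U^kN .$$
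*Then $m\succeq n$.*

*Proof.* Both modules are sums of cyclic graded modules, and it suffices to treat each summand of $N$ separately. The case $n=0$ is trivial. So let $N$ be generated by $e$, with $U^re=0$ for a minimal $r\le\infty$, and let $n=U^be$ with $b<r$.

Let $e_i$ generate the cyclic summands of $M$, with $U$-orders $r_i\le\infty$. Write $m=\sum_{i\in I}U^{a_i}e_i$ with $a_i<r_i$. We claim that some $i\in I$ satisfies
$$a_i\le b\quad\text{and}\quad r_i-a_i\ge r-b. \tag{4}$$

Otherwise, let $j$ be the maximum of $r_i-a_i$ over those $i\in I$ with $a_i\le b$, taking $j=0$ if there are none. Then $j<r-b$ and $U^jm\in U^{j+b+1}M$. But $U^jn=U^{j+b}e$ does not lie in $U^{j+b+1}N$. This contradicts the hypothesis.

For $i$ satisfying (4), send $e_i$ to $U^{b-a_i}e$ and all other generators to zero. This map is well defined by (4), and it sends $m$ to $n$. ∎

**Proposition 13.** *If $T_0$ and $T_1$ are null-homologous transverse knots and $T_0$ flows to $T_1$, then $\mathfrak T(T_1)\succeq\mathfrak T(T_0)$.*

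*Proof.* Let $J$ be the $j$-fold stabilization of $J_k$. By (A) and Lemma 11, for $i=0,1$,
$$\mathfrak T(T_i\#J)=0\iff U^j\,\mathfrak T(T_i)\in U^kH(T_i).$$
Lemma 10 therefore supplies the hypothesis of Lemma 12. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $T_\pm$ have $n_\pm$ components, and realize each as a proper sublink of a binding. Write $(S,\varphi)$ for the open book chosen for $T_-$.

Compose the given cobordism $\Sigma$ with the cobordism of Lemma 9, rescaling and inserting a piece of symplectization as usual. This gives a symplectic cobordism $\Sigma'=\Sigma\cup P_{n_+}$ from $T_-$ to the knot $\kappa T_+$. Every component of $\Sigma$ meets $T_+$, so $\Sigma'$ is connected. Let $g$ be its genus.

Relative to $T_-$, the surface $\Sigma'$ is the boundary connected sum of $P_{n_-}$ and $F_g$ along the positive boundary. Boundary connected sum of open books realizes the transverse connected sum of the binding components involved. Hence the positive boundary of $\Sigma'$, as a binding component of $(S\cup\Sigma',\varphi\cup\mathrm{id})$, is $\kappa T_-\#B_g$.

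By Proposition 8, this knot flows to $\kappa T_+$. Propositions 6 and 13 and Lemma 7 give
$$\mathfrak T(T_+)\sim\mathfrak T(\kappa T_+)\succeq\mathfrak T(\kappa T_-\#B_g)\sim\mathfrak T(\kappa T_-)\sim\mathfrak T(T_-).$$
Both end classes are homogeneous, so a homogeneous component of the resulting map also sends $\mathfrak T(T_+)$ to $\mathfrak T(T_-)$. ∎

**Proof of Theorem 2.** It suffices to perturb the Lagrangian $L$ to a symplectic cobordism between the positive transverse push-offs of its ends. This perturbation is known (compare [CGHS, EG]), and we recall it.

Near each component of $\Lambda_\pm$, choose coordinates with $\xi_\pm=\ker(dt-y\,dx)$, where $x$ orients the component. On the symplectization, $\lambda=q(dt-y\,dx)$ with $q>0$. Thus $(t,qy)$ are cotangent coordinates over the cylinder with coordinates $(q,x)$, and $d\lambda=-d\lambda_{\rm can}$. Extend these coordinates to a Weinstein neighbourhood of a compact truncation of the completed $L$.

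Since $L$ has no caps, (∗) gives a 1-form $\mu$ on $L$ with $d\mu>0$ and $\mu=c_\pm q\,dx$ on the ends, where $c_-=1$ and $c_+$ is large. For small $\varepsilon>0$, the form $d\lambda$ restricts to $\varepsilon\,d\mu>0$ on the graph of $-\varepsilon\mu$. The ends of this graph are the cylinders over $\{t=0,\ y=-\varepsilon c_\pm\}$, which are the positive transverse push-offs. Now apply Theorem 1. ∎

**Proof of Corollary 3.** Near an interior point of the surface, choose Darboux coordinates in which it is a complex line. Change $\lambda$ by a compactly supported exact form so that it is radial there, and remove a small ball. This gives a symplectic cobordism to $T$ from the standard transverse unknot in the standard $S^3$, whose invariant is $1\in\mathbb F[U]$. Theorem 1 gives a map $H(T)\to\mathbb F[U]$ sending $\mathfrak T(T)$ to $1$, which splits off the required summand. ∎

**Proof of Corollary 4.** Regard $\mathbb R^3$ as the complement of a point in $S^3$. Reversing the orientation of the cobordism if necessary, assume $\epsilon=1$.

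The class $\widehat{\mathfrak L}$ vanishes exactly when $\mathfrak L$ is divisible by $U$. Module maps preserve this divisibility, so Theorem 2 proves the first assertion.

Suppose now that both ends are knots and that the cobordism has a cap. Its other component is then a Lagrangian filling of $\Lambda_+$. The perturbation above makes it a symplectic filling of the transverse push-off in $B^4$. Corollary 3 gives $\widehat{\mathfrak L}(\Lambda_+)\ne0$, a contradiction. ∎
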